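\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mthm}[thm]{Main Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ta}{\tilde\alpha}
\newcommand{\hS}{\hat\Sigma}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[The Casselman--Shahidi conjecture]{The Casselman--Shahidi conjecture for all quasi-split groups, and its non-generic form}
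\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Casselman and Shahidi conjectured that the standard intertwining operator attached to a generic tempered representation becomes entire after division by its Langlands--Shahidi $L$-factors. Luo proved this for $p$-adic groups of classical type. We prove it for all quasi-split $p$-adic groups by a uniform argument. We also extend it to every parabolic subgroup and every irreducible inducing representation whose cuspidal support either is generic or satisfies Langlands' formula for the Plancherel measure. This covers all irreducible inducing data for quasi-split classical groups. These results come from a theorem valid for every reductive $p$-adic group: the poles of the inverse intertwining operator of a standard module are cleared by any element of the Bernstein center that vanishes on a certain explicit part of the tempered dual.
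\end{abstract}
\maketitle

\section{introduction}
Let $G$ be a quasi-split connected reductive group over a $p$-adic field $F$, let $P=MN$ be a maximal parabolic subgroup, and let $r_1\oplus\dots\oplus r_m$ be the adjoint action of ${}^LM$ on the Lie algebra of ${}^LN$. Let $\sigma$ be a generic tempered representation of $M$, with standard intertwining operator $M(s,\sigma)$. Casselman and Shahidi \cite[p.~563]{CS} conjectured that
\begin{equation}\label{eq:CS}
M^*(s,\sigma):=\prod_{i=1}^mL(is,\sigma,r_i)^{-1}\,M(s,\sigma)
\end{equation}
is holomorphic on $\C$. Luo \cite{Luo} proved this for classical groups, deduced it for all groups of type $A_n$, $B_n$, $C_n$, $D_n$, and left the exceptional groups open. We extend his theorem in three directions.
\begin{enumerate}[(i).]
\item \emph{All quasi-split groups.} The operator \eqref{eq:CS} is entire and nowhere zero for every $G$ (Corollary \ref{cor:CS}).
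\item \emph{Non-generic and non-tempered data.} Holomorphy holds for every parabolic subgroup and every irreducible inducing representation, under a hypothesis on the cuspidal support alone (Main Theorem \ref{main}). The hypothesis holds for all generic supports, and conjecturally for all supports in all reductive groups. For quasi-split classical groups it is known, so there no condition on the inducing representation remains (Corollary \ref{cor:cl}).
\item \emph{All reductive groups.} With no hypothesis, and in any characteristic, we bound the poles in terms of the Bernstein center (Theorem \ref{thm:center}).
\end{enumerate}

For $GL_n$ the holomorphy follows from the work of M{\oe}glin--Waldspurger \cite{MW}. Luo compares different factorizations of $M(s,\sigma)$, using the classification of generic discrete series. Finer bounds for non-tempered data are due to Luo \cite{Luo2} for Speh representations in classical groups, and to Droschl \cite{Dro1,Dro2} for $GL_n$. Chen \cite{Chen} studies analogous operators on the spectral side of the Langlands correspondence.

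The closest recent work concerns Hecke algebras. Solleveld \cite{Sol} proved the generalized injectivity conjecture of \cite{CS} by reducing it to graded Hecke algebras with equal parameters. For those algebras Ciubotaru \cite{Ciu} computed the Jantzen filtration of standard modules. His formula bounds the number of steps by the codimension of a nilpotent orbit, which is the Hecke algebra counterpart of our Step 3 for generic supports. Together these papers should lead to another proof of (i), although we have not seen it carried out. Non-generic supports produce unequal parameters, which the main theorem of \cite{Ciu} does not cover. Our proof works on the group itself and uses no classification of discrete series.

Here is the idea. The difficulty lies in the half-plane $\operatorname{Re}(s)<0$, where the operator is a scalar multiple of the inverse of the operator attached to a standard module. Deform that standard module over $\C[[t]]$. The cokernel of the deformed operator has finite length, and its constituents have smaller Langlands exponents. We prove that
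\[
\textbf{a central element that kills the smaller standard families kills this cokernel.}
\]
It is essential that the element itself does so, and not merely a power of it. The order of the pole is then bounded by the order of vanishing of that element. The argument is modeled on Franke's filtration of automorphic forms \cite{Fr}.

We then construct such an element, with the order of vanishing predicted by the $L$-factor, as the integral of an equivariant Euler class over a flag variety. Euler classes play a similar role in Lusztig's induction theorem \cite{Lus}. The vanishing we need comes from the optimality argument of Kempf, Ness and Kirwan \cite{Kir}.

Section \ref{sec:main} states the results and derives the corollaries. Section \ref{sec:proof} proves Theorem \ref{thm:center}, and then proves the Main Theorem using an auxiliary complex Lie algebra. Section \ref{sec:models} constructs that Lie algebra.

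\section{main theorem}\label{sec:main}
Let $F$ be a non-archimedean local field with residue field of order $q$, and let $G$ be the group of $F$-points of a connected reductive $F$-group. Representations are smooth and complex. Levi subgroups contain a fixed maximal split torus, and $W$ is the Weyl group of that torus. We use freely the geometric lemma, Casselman's criterion, second adjointness and the Langlands classification \cite{Ren}.

\subsection{Induced representations and the Bernstein center}
For a Levi subgroup $M$ put $\fa_M^*=X(M)_F\otimes\R$. Its complexification is the Lie algebra of $Z(\hat M)^{W_F}$, a subspace of the dual Lie algebra $\hat\fg$. Fix an ${}^LG$-invariant symmetric bilinear form on $\hat\fg$ that is positive definite on the real span of the cocharacters of a maximal torus. It gives compatible $W$-invariant inner products on the spaces $\fa_M^*$.

For $\lambda\in\fa^*_{M,\C}$ let $\chi_\lambda$ be the associated unramified character, so that $\chi_{\chi\otimes s}=|\chi|^s$, and put $\pi_\lambda=\pi\otimes\chi_\lambda$. For $P=MN$ we write $I_P$ and $r_P$ for normalized induction and the normalized Jacquet functor, and $\fa_P^{*+}\subset\fa_M^*$ for the open chamber of $P$. Every irreducible representation $\pi$ of $G$ is the Langlands quotient of some $I_P(\sigma_\nu)$ with $P$ standard, $\sigma$ irreducible tempered and $\nu\in\fa_P^{*+}$. We put $\nu(\pi)=\nu$.

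The Bernstein center $\cZ(G)$ is the ring of regular functions on the variety of cuspidal supports \cite{BD}. For an irreducible representation $\pi$ of a Levi subgroup, $z(\pi)$ denotes the value of $z\in\cZ(G)$ at the cuspidal support of $\pi$. Write this support as $(M_0,\rho_\lambda)$ with $\rho$ unitary and $\lambda\in\fa^*_{M_0}$, and put
\[\|\pi\|:=|\lambda|.\]
If $\sigma$ is an irreducible tempered representation of $M$, the corresponding $\lambda$ is orthogonal to $\fa_M^*$. Hence
\begin{equation}\label{eq:pyth}
\|\sigma_\nu\|^2=\|\sigma\|^2+|\nu|^2\qquad(\nu\in\fa_M^*).
\end{equation}

\subsection{Intertwining operators}
Let $P,P'$ have Levi factor $M$. For $\tau$ of finite length, let $J_{P'|P}(\tau_\lambda):I_P(\tau_\lambda)\to I_{P'}(\tau_\lambda)$ be the standard intertwining operator. For a reduced root $\alpha$ of $M$, let $M_\alpha\supset M$ be the corresponding Levi subgroup in which $M$ is maximal. We use the following facts from \cite[IV, V]{Wal}.
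\begin{enumerate}[(J1)]
\item $J_{P'|P}(\tau_\lambda)$ is rational in $\chi_\lambda$, natural in $\tau$, and compatible with induction in stages. It is a product of operators induced from the groups $M_\alpha$, one for each wall separating $P$ from $P'$. The factor for $\alpha$ depends only on $\langle\lambda,\alpha^\vee\rangle$.
\item If $\tau$ is tempered, $J_{\bar P|P}(\tau_\lambda)$ is holomorphic for $\operatorname{Re}\lambda\in\fa_P^{*+}$. If $\tau$ is also irreducible, the image there is the Langlands quotient.
\item If $\sigma$ is irreducible tempered, then $J_{P|\bar P}(\sigma_\lambda)J_{\bar P|P}(\sigma_\lambda)=\mu(\sigma_\lambda)^{-1}$. Here Harish-Chandra's function $\mu$, taken up to a positive constant, is the product over the reduced roots $\alpha$ in $N$ of non-zero meromorphic functions $\mu^{M_\alpha}$ of $\langle\lambda,\alpha^\vee\rangle$. For imaginary $\lambda$ the two operators are adjoint.
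\end{enumerate}

\subsection{Local factors}
Let $\hS_M$ be the set of non-zero weights of $\fa_M^*$ on $\hat\fg$. For $b\in\hS_M$, let $r_b$ be the representation of ${}^LM$ on the $b$-weight space. Let $\hS(P)$ be the set of weights that are positive on $\fa_P^{*+}$. We normalize local factors so that twisting by $\chi_\lambda$ replaces $s$ by $s+b(\lambda)$. In some conventions this replaces $r_b$ by its contragredient, which accounts for the $\sigma^\vee$ in \cite[\S4]{Luo}.

If $P$ is maximal, then $\hS(P)=\{b,2b,\dots,mb\}$ and $r_{ib}=r_i$. Let $\ta\in\fa_M^*$ be the vector orthogonal to $\fa_G^*$ with $b(\ta)=1$. Then $M(s,\sigma)$ is $J_{\bar P|P}(\sigma_{s\ta})$ followed by translation by a Weyl element.

Let $\rho$ be an irreducible unitary supercuspidal representation of a Levi subgroup $M_0$. We consider two types of $\rho$. Each comes with factors $\gamma(s,\rho,r_c)$, $c\in\hS_{M_0}$, such that for every reduced root $\alpha$
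\begin{equation}\label{eq:mu}
\mu^{M_\alpha}(\rho_\lambda)=\prod_{c\in\hS_{M_0}\cap\R\alpha^\vee}\gamma(c(\lambda),\rho,r_c)
\end{equation}
up to a nowhere vanishing entire function.
\begin{enumerate}[(I)]
\item $F$ has characteristic zero, $G$ is quasi-split and $\rho$ is generic. We take Shahidi's $\gamma$-factors. Then \eqref{eq:mu} is \cite[Corollary 3.6]{Sh90}.
\item There is a discrete parameter $\phi:W_F\times SL_2(\C)\to{}^LM_0$, bounded on $W_F$, such that \eqref{eq:mu} holds for the Artin factors $\gamma(s,\rho,r_c):=\gamma(s,r_c\circ\phi)$. This is Langlands' conjectural formula for the Plancherel measure.
\end{enumerate}
Both types are preserved by unitary unramified twists, and by replacing $G$ with a Levi subgroup containing $M_0$.

Let $M\supset M_0$, and let $\sigma$ be an irreducible tempered representation of $M$ with cuspidal support $(M_0,\rho_\lambda)$, $\lambda\in\fa^*_{M_0}$. For $b\in\hS_M$ put
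\begin{equation}\label{eq:gamma}
\gamma(s,\sigma,r_b):=\prod_{c\in\hS_{M_0},\ c|_{\fa_M^*}=b}\gamma(s+c(\lambda),\rho,r_c).
\end{equation}
Define $L(s,\sigma,r_b)^{-1}$ to be the polynomial in $q^{-s}$ with constant term $1$ that has the same zeros as $\gamma(s,\sigma,r_b)$, counted with multiplicity.

Finally, let $\pi$ be any irreducible representation of $M$ with cuspidal support $(M_0,\rho_\xi)$, $\xi\in\fa_{M_0}^*$. It is the Langlands quotient of some $I^M_{P_1}(\sigma_\nu)$, where $P_1$ has Levi factor $M_1\supset M_0$ and $\sigma$ has support $(M_0,\rho_{\xi-\nu})$. Put
\begin{equation}\label{eq:L}
L(s,\pi,r_b):=\prod_{c\in\hS_{M_1},\ c|_{\fa_M^*}=b}L(s+c(\nu),\sigma,r_c).
\end{equation}

\begin{mthm}\label{main}
Let $\pi$ be an irreducible representation of a Levi subgroup $M$ of $G$, with cuspidal support $(M_0,\rho_\xi)$ where $\rho$ is of type {\rm(I)} or {\rm(II)}. For all parabolic subgroups $P,P'$ with Levi factor $M$, the operator
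\[
J^*_{P'|P}(\pi_\lambda):=\prod_{b\in\hS(P)\cap\hS(\bar P')}L(b(\lambda),\pi,r_b)^{-1}\cdot J_{P'|P}(\pi_\lambda)
\]
is holomorphic on all of $\fa^*_{M,\C}$.
\end{mthm}

\begin{rem}\label{rem:L}
These $L$-factors are the expected ones. For generic $\pi$ in type (I), formula \eqref{eq:gamma} is the multiplicativity of \cite[Theorem 3.5]{Sh90}, and the remaining definitions are those of \cite[\S7]{Sh90}. In type (II), suppose that a tempered $\sigma$ has a bounded parameter $\phi_\sigma$ with the same infinitesimal parameter as the twist of $\phi$ by $\lambda$. Then \eqref{eq:gamma} equals $\gamma(s,r_b\circ\phi_\sigma)$. The $L$-factor of a bounded parameter has no pole with $\operatorname{Re}(s)>0$, so the two $L$-factors in this $\gamma$-factor do not cancel. Hence $L(s,\sigma,r_b)=L(s,r_b\circ\phi_\sigma)$.
\end{rem}

\begin{cor}[Casselman--Shahidi conjecture]\label{cor:CS}
Let $F$ have characteristic zero and let $G$ be any quasi-split group. For $P$ maximal and $\sigma$ irreducible, generic and tempered, $M^*(s,\sigma)$ is entire and nowhere zero.
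\end{cor}

\begin{cor}\label{cor:cl}
Let $F$ have characteristic zero and let $G$ be a quasi-split symplectic, special orthogonal or unitary group. Let $\tau\otimes\sigma$ be any irreducible representation of a Levi subgroup $GL_k\times G_{n_0}$. Let $\alpha(s,\tau,\sigma)$ be the product of the Rankin--Selberg factor at $s$ and the symmetric square, exterior square or Asai factor at $2s$ specified in \cite[\S2]{Luo}, formed with the Langlands parameters of $\tau$ and $\sigma$. Then the standard intertwining operator on $\tau|\det|^s\rtimes\sigma$, divided by $\alpha(s,\tau,\sigma)$, is entire.
\end{cor}

\begin{proof}[Proof of Corollaries \ref{cor:CS} and \ref{cor:cl}]
By Rodier's heredity theorem, a generic representation has generic cuspidal support. So the holomorphy in Corollary \ref{cor:CS} follows from Main Theorem \ref{main} and Remark \ref{rem:L}.

For the non-vanishing we follow \cite{Luo}. By \cite[Theorem 1.1]{HO}, the $L$-factors of a generic tempered representation have no poles with $\operatorname{Re}(s)>0$. Together with (J2), this settles the case $\operatorname{Re}(s)>0$. The Whittaker functionals $\Lambda(s)$ and $\Lambda'(s)$ on the source and the target are entire and nowhere zero \cite[Proposition 3.1]{Sh81}. By \cite[Theorem 3.5]{Sh90} we have, up to a unit,
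\[\Lambda(s)=\prod_iL(1-is,\sigma^\vee,r_i)\cdot\Lambda'(s)\circ M^*(s,\sigma).\]
The product is holomorphic for $\operatorname{Re}(s)\le0$, so $M^*(s,\sigma)\ne0$ there.

For the groups of Corollary \ref{cor:cl}, every $\rho$ is of type (II) by \cite[Proposition 2.3.1]{Art} and \cite[Proposition 3.3.1]{Mok}. The infinitesimal parameter of a tempered representation is that of its cuspidal support \cite{Moe,Xu}. For even orthogonal groups this holds up to an outer automorphism, which does not change $\alpha(s,\tau,\sigma)$. By Remark \ref{rem:L} and \eqref{eq:L}, the factor in Main Theorem \ref{main} is therefore $\alpha(s,\tau,\sigma)$.
\end{proof}

Behind the Main Theorem is the following result, which needs no hypothesis.

\begin{thm}\label{thm:center}
Let $G$ be any connected reductive group over $F$, let $P=MN$ be any parabolic subgroup, and let $\sigma$ be an irreducible tempered representation of $M$. Suppose that $z\in\cZ(G)$ kills every irreducible tempered representation $\pi$ of $G$ with $\|\pi\|>\|\sigma\|$. Then
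\[z(\sigma_\lambda)\,J_{\bar P|P}(\sigma_\lambda)^{-1}=z(\sigma_\lambda)\,\mu(\sigma_\lambda)\,J_{P|\bar P}(\sigma_\lambda)\]
is holomorphic for $\operatorname{Re}\lambda\in\fa_P^{*+}$.
\end{thm}

\begin{rem}
Corollary \ref{cor:cl} is the only result here that relies on the endoscopic classification. Outside Corollary \ref{cor:CS}, we claim only an upper bound for the order of the poles. It need not be attained, and it does not supersede the bounds of \cite{Luo2,Dro1,Dro2}. We do not prove that every $\rho$ is of type (II). For a support not known to be of either type, what we obtain is Theorem \ref{thm:center}.
\end{rem}

\section{proof of main theorem \ref{main}}\label{sec:proof}
We begin with three lemmas leading to Theorem \ref{thm:center}. Fix a standard parabolic subgroup $P=MN$, possibly $G$ itself, and $\nu\in\fa_P^{*+}$. For a representation $\Pi$ of $G$ of finite length, let $\cR\Pi$ be the summand of $r_{\bar P}\Pi$ whose generalized central characters have absolute value $\chi_\nu$. The functor $\cR$ is exact.

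Let $\tau$ be a representation of $M$ of finite length with $\tau_{-\nu}$ tempered. Regard $\chi_{t\nu}$ as a character with values in $\C[[t]]^\times$, and form the $\C[[t]][G]$-modules
\[X=I_P(\tau\otimes\chi_{t\nu}),\qquad X'=I_{\bar P}(\tau\otimes\chi_{t\nu}).\]
By (J2), the Taylor expansion of $J_{\bar P|P}(\tau_{t\nu})$ is a map $J:X\to X'$. Let $J_0:I_P\tau\to I_{\bar P}\tau$ be its reduction modulo $t$, and put $C=X'/JX$. Parts (a)--(c) of the first lemma are standard.

\begin{lem}\label{lem:Langlands}
\begin{enumerate}[\rm(a)]
\item $\cR I_P\tau\simeq\tau$, and evaluation at $1$ gives $\cR I_{\bar P}\tau\simeq\tau$.
\item Let $\pi$ be irreducible with $|\nu(\pi)|\le|\nu|$. If $\nu(\pi)\neq\nu$, then $\cR\pi=0$. If $\pi$ is the Langlands quotient of $I_P(\sigma_\nu)$, then $\cR\pi\simeq\sigma_\nu$.
\item Every constituent $\pi$ of $I_{\bar P}\tau$ has $\nu(\pi)=\nu$ or $|\nu(\pi)|<|\nu|$.
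\item $J$ is injective, $t^nX'\subset JX$ for some $n$, $\cR J_0$ is bijective, and $\cR C=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P'$ be a parabolic subgroup with Levi factor $M'$, let $\sigma'$ be tempered, and let $\nu'\in\fa_{M'}^*$ be dominant. Filter $r_{\bar P}I_{P'}(\sigma'_{\nu'})$ by the geometric lemma. By Casselman's criterion, a real central exponent of the piece indexed by $w\in W$ is the projection to $\fa_M^*$ of $w\nu'$ minus a non-negative combination of roots in $N$. If this exponent is $\nu$, then $|\nu|^2\le(w\nu',\nu)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:exp}
|\nu'|>|\nu|,\qquad\text{or}\qquad \nu'=\nu\ \text{ and }\ w\in W^M,
\end{equation}
where $W^M$ is the Weyl group of $M$.

Taking $\nu'=\nu$ and $P'=P$ or $\bar P$ gives (a). Applying \eqref{eq:exp} to the standard module of $\pi$ gives the first assertion of (b). The Langlands quotient of $I_P(\sigma_\nu)$ embeds in $I_{\bar P}(\sigma_\nu)$, so Frobenius reciprocity and (a) give the second. For (c), the functor $\cR$ attached to $\nu(\pi)$ does not kill $\pi$. So \eqref{eq:exp} applies with $(\nu(\pi),\nu)$ in place of $(\nu,\nu')$.

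For (d), first let $\tau$ be irreducible. No coroot occurring in (J1) or (J3) vanishes on $\nu$. So $\mu$ and $J_{P|\bar P}$ restrict to meromorphic functions of $t$, with $\mu\neq0$, and $J$ has an inverse with a pole of finite order. The image of $J_0$ is the Langlands quotient, so $\cR J_0$ is bijective by (a) and (b). These three assertions pass to all $\tau$ by naturality and the snake lemma. Finally, $C$ has a finite filtration whose graded pieces are quotients of $C/tC=\operatorname{coker}J_0$. Hence $\cR C=0$.
\end{proof}

\begin{lem}\label{lem:temp}
Let $\ell\ge0$, and suppose that $z\in\cZ(G)$ kills every irreducible tempered $\pi$ with $\|\pi\|>\ell$. Then $z$ kills every tempered representation $\Pi$ of finite length all of whose constituents satisfy $\|\pi\|>\ell$.
\end{lem}

\begin{proof}
Let $K$ be a compact open subgroup, with idempotent $e_K$. Harish-Chandra's Plancherel theorem \cite[VII.2, VIII.1]{Wal} identifies the Schwartz algebra of $G$ with the algebra of smooth invariant families of operators on the representations induced from discrete series. Only finitely many families have $K$-fixed vectors, and $\|\cdot\|$ is constant on each family. So there is a $K$-biinvariant Schwartz function $f$ such that, for irreducible tempered $\pi$,
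\[\pi(f)=\pi(e_K)\ \text{ if }\|\pi\|>\ell,\qquad \pi(f)=0\ \text{ otherwise}.\]
The function $(ze_K)*f$ acts by zero on the whole tempered dual, so it is zero.

Admissible tempered representations are, functorially, modules over the Schwartz algebra \cite[III.7]{Wal}. The operator $\Pi(f)$ is the identity on the $K$-fixed vectors of each constituent of $\Pi$, so it is invertible on $\Pi^K$. Hence $z\Pi^K=\Pi((ze_K)*f)\Pi^K=0$ for every $K$.
\end{proof}

The next lemma is the key point.

\begin{lem}\label{lem:null}
Let $z$ and $\ell$ be as in Lemma \ref{lem:temp}. Let $\Pi$ be a representation of $G$ of finite length whose constituents $\pi$ all have the same cuspidal support $\theta$ and satisfy
\begin{equation}\label{eq:height}
\|\pi\|^2-|\nu(\pi)|^2>\ell^2 .
\end{equation}
Then $z\Pi=0$.
\end{lem}

\begin{proof}
Finitely many irreducible representations have support $\theta$. List the distinct values $\nu(\pi)$, for those $\pi$ that satisfy \eqref{eq:height}, as $\nu_1,\nu_2,\dots$ in order of non-decreasing length. We prove by induction on $j$ that $z\Pi=0$ whenever all constituents of $\Pi$ have $\nu(\pi)\in\{\nu_1,\dots,\nu_j\}$. For $j=0$ we have $\Pi=0$.

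Take $\nu=\nu_j$, the standard parabolic subgroup $P$ with $\nu\in\fa_P^{*+}$, and $\tau=\cR\Pi$. By Lemma \ref{lem:Langlands}(b), \eqref{eq:pyth} and \eqref{eq:height}, the constituents of $\tau_{-\nu}$ are tempered with $\|\cdot\|>\ell$. Casselman's criterion then shows that $\tau_{-\nu}$ is tempered. Form $J:X\to X'$ as above and put
\[D=X'/tJX.\]
There are maps
\[I_P\tau=X/tX\xrightarrow{\ \iota\ }D\xrightarrow{\ \varpi\ }X'/tX'=I_{\bar P}\tau,\qquad\varpi\iota=J_0,\]
where $\iota$ is injective with cokernel $C$ and $\varpi$ is surjective. By Lemma \ref{lem:Langlands}(d), $\cR\iota$ is bijective.

\underline{The element $z$ kills $D$.} By Lemma \ref{lem:Langlands}(d), $D$ is a quotient of $I_{\bar P}\tau'$, where $\tau'$ is $\tau\otimes\chi_{t\nu}$ modulo $t^{n+1}$. Define $z'\in\cZ(M)$ by $z'(\omega)=z(\omega_\nu)$. By \cite[2.13--2.16]{BD}, the action of $z$ on $I_{\bar P}\tau'$ is induced by the action of $z'$ on $\tau'_{-\nu}$.

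Let $\omega$ be an irreducible tempered representation of $M$ with $\|\omega\|>\ell$. For imaginary $\lambda$ the constituents of $I_P(\omega_\lambda)$ are tempered, so $z(\omega_\lambda)=0$. By holomorphy this holds for all $\lambda$, and so $z'(\omega)=0$. Lemma \ref{lem:temp}, applied to $M$, shows that $z'$ kills $\tau'_{-\nu}$. Hence $zD=0$.

\underline{Gluing $\Pi$ to $D$.} Let $v:\Pi\to I_{\bar P}\tau$ be adjoint to the projection $r_{\bar P}\Pi\to\tau$. By Lemma \ref{lem:Langlands}(a), $\cR v$ is bijective. Second adjointness gives $\Hom_G(I_P\tau,Y)=\Hom_M(\tau,\cR Y)$, naturally in $Y$. So there is a map $u:I_P\tau\to\Pi$ with $vu=J_0$. Put
\[E=\{(y,y')\in\Pi\oplus D:\ v(y)=\varpi(y')\},\qquad \Pi'=E/(u,\iota)(I_P\tau).\]
Since $\cR v$ is bijective, so is $\cR E\to\cR D$. Since $\cR\iota$ is bijective, it follows that $\cR\Pi'=0$.

Every constituent of $\Pi'$ is a constituent of $\Pi$ or of $I_{\bar P}\tau$, and so has support $\theta$. By Lemma \ref{lem:Langlands}(b) and (c), its Langlands exponent lies in $\{\nu_1,\dots,\nu_{j-1}\}$. By induction $z\Pi'=0$, that is, $zE\subset(u,\iota)(I_P\tau)$. On the other hand, $zD=0$ gives $zE\subset\Pi\oplus0$. Since $\iota$ is injective, $zE=0$. Since $\varpi$ is surjective, $E$ maps onto $\Pi$. Therefore $z\Pi=0$.
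\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:center}]
We may assume that $P$ is standard. Let $\operatorname{Re}\lambda=\nu\in\fa_P^{*+}$. Absorb $\operatorname{Im}\lambda$ into $\sigma$, which does not change $\|\sigma\|$, and take $\tau=\sigma_\nu$.

By Lemma \ref{lem:Langlands}, $C$ has finite length, and its constituents $\pi$ have the cuspidal support of $\sigma_\nu$ and satisfy $|\nu(\pi)|<|\nu|$. By \eqref{eq:pyth} they satisfy \eqref{eq:height} with $\ell=\|\sigma\|$. So $zX'\subset JX$ by Lemma \ref{lem:null}. The element $z$ acts on $X'$ by the Taylor series of $z(\sigma_{\nu+t\nu})$. Thus the operator in the theorem is regular at $t=0$ on the line $\lambda+t\nu$.

By (J1) and (J3), its polar set is a union of hyperplanes $\langle\cdot,\alpha^\vee\rangle=\text{const}$, and all of these are transverse to $\nu$. A pole along one of them would show on such a line through a general point of it. So there are no poles in the stated region.
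\end{proof}

We now construct the central element. Write $\fa^*=\fa_{M_0}^*$. For meromorphic functions of one variable, $f\sim g$ means that $f$ and $g$ have the same order at every real point. An $\mathfrak{sl}_2$-triple is allowed to be zero.

A \emph{Lie model} of $\rho$ consists of the following data:
\begin{itemize}
\item a complex reductive Lie algebra $\fg$ with a Cartan subalgebra $\ft$, and a real form $\ft_\R$ of $\ft$ on which the roots are real;
\item an invariant symmetric bilinear form on $\fg$ that is positive definite on $\ft_\R$;
\item an isometric inclusion $\fa^*\subset\ft_\R$, and an element $h_0\in\ft_\R$.
\end{itemize}
These data are subject to two conditions.
\begin{enumerate}[(M1)]
\item $h_0$ is the neutral element of an $\mathfrak{sl}_2$-triple commuting with $\fa^*$, and the common centralizer in $\fg$ of this triple and $\fa^*$ is $\fa^*_\C$.
\item Every root $\beta$ of $\fg$ restricts on $\fa^*$ to $0$ or to an element of $\hS_{M_0}$. For each $c\in\hS_{M_0}$,
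\[\gamma(s,\rho,r_c)\sim\prod_{\beta|_{\fa^*}=c}\frac{s+\beta(h_0)/2}{s+\beta(h_0)/2-1}.\]
\end{enumerate}

\begin{prop}\label{prop:model}
Every $\rho$ of type {\rm(I)} or {\rm(II)} has a Lie model.
\end{prop}

We prove this in Section \ref{sec:models}. Fix a Lie model for the rest of the present section. The next lemma is a form of an observation of Heiermann \cite{Hei06}.

\begin{lem}\label{lem:triple}
Let $M\supset M_0$, and let $\sigma$ be an irreducible tempered representation of $M$ with support $(M_0,\rho_\lambda)$, $\lambda\in\fa^*$. Then $h_0+2\lambda$ is the neutral element of an $\mathfrak{sl}_2$-triple in $\fg$ that commutes with $\fa_M^*$.
\end{lem}

\begin{proof}
The representation $\sigma$ is a summand of a representation induced from a discrete series. After conjugating in $M$, this discrete series lives on a Levi subgroup between $M_0$ and $M$ and has the same support. So we may assume that $\sigma$ is a discrete series.

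By Heiermann's theorem \cite[Corollaires 8.6, 8.7]{Hei04}, the function $\mu^M$ then has a pole of order $\dim\fa^*-\dim\fa_M^*$ at $\rho_\lambda$. Here the order is the sum of the orders of the poles of the factors $\mu^{M_\alpha}$, with zeros counted negatively.

Let $\fm$ and $\fm_0$ be the centralizers in $\fg$ of $\fa_M^*$ and $\fa^*$. Put $x=\lambda+h_0/2$, and let $\fm(j)$ and $\fm_0(j)$ be the $j$-eigenspaces of $\ad x$. By \eqref{eq:mu} and (M2), the order of the pole equals
\[\bigl(\dim\fm(1)-\dim\fm(0)\bigr)-\bigl(\dim\fm_0(1)-\dim\fm_0(0)\bigr).\]
On $\fm_0$ we have $\ad x=\ad h_0/2$. By (M1) and $\mathfrak{sl}_2$-theory, the second bracket is $-\dim\fa^*$. Hence $\dim\fm(0)-\dim\fm(1)=\dim\fa_M^*$.

The connected group attached to $\fm(0)$ has finitely many orbits on $\fm(1)$ \cite{Vin}. So there is $e\in\fm(1)$ with $[\fm(0),e]=\fm(1)$. By the dimension count, the centralizer of $e$ in $\fm(0)$ is $\fa^*_{M,\C}$. The graded Jacobson--Morozov theorem gives a triple $(e,h,f)$ in $\fm$ with $h\in\fm(0)$. Then $x-h/2$ lies in $\fm(0)$ and commutes with $e$, so it lies in $\fa_{M,\C}^*$. It is also orthogonal to $\fa_M^*$, because $\lambda$ is, and because $h,h_0\in[\fm,\fm]$. So $h=2x$.
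\end{proof}

Fix $x\in\ft_\R$. Let $\fs\subset\ft_\R$ be a subspace and $\eta\in\fs$. We call $(\fs,\eta)$ \emph{admissible} if $2(x-\eta)$ is the neutral element of an $\mathfrak{sl}_2$-triple commuting with $\fs$. In that case $x-\eta$ is orthogonal to $\fs$.

\begin{lem}\label{lem:poly}
Let $(\R\nu,\nu)$ be admissible, and put
\[d=\#\{\beta:\beta(\nu)>0,\ \beta(x)=1\}-\#\{\beta:\beta(\nu)>0,\ \beta(x)=0\},\]
where $\beta$ runs over the roots of $\fg$. There is a homogeneous polynomial $p$ of degree $d$ on $\ft$, with $p(\nu)>0$, such that for every admissible $(\fs,\eta)$:
\begin{enumerate}[\rm(a)]
\item if $|\eta|<|\nu|$, then $p$ vanishes on $\fs$;
\item if $|\eta|=|\nu|$, then $p(\eta)\in\{0,p(\nu)\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H$ be the centralizer of $x$ in the adjoint group of $\fg$. It is connected and reductive. Let $T\subset H$ be the maximal torus attached to $\ft$, and let $V$ be the $1$-eigenspace of $\ad x$ on $\fg$. The roots with $\beta(\nu)\le0$ define a parabolic subgroup $Q\subset H$ and a $Q$-stable subspace $V^-\subset V$. On the projective variety $H/Q$ consider the vector bundle $\mathcal E=H\times_Q(V/V^-)$. Its rank is $\dim H/Q+d$. Put
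\[p=\int_{H/Q}c^T_{\rm top}(\mathcal E)\in H_T^{2d}({\rm pt}).\]
We view $p$ as a polynomial on $\ft$, identifying the first Chern class of a character with its differential. Since $\mathcal E$ is $H$-equivariant, $p$ is invariant under the Weyl group of $H$.

Let $(\fs,\eta)$ be admissible, with triple $(e,h,f)$, and suppose $|\eta|\le|\nu|$. Then $e\in V$, so $e$ defines a section of $\mathcal E$. This section vanishes at $gQ$ exactly when $g^{-1}e\in V^-$. It is invariant under the identity component $S$ of the centralizer of $e$ in $T$. The Lie algebra of $S$ contains the image of $\fs$.

\underline{The $S$-fixed zeros of the section.} Let $gQ$ be one of them. Since $g^{-1}Sg\subset Q$, we may choose $g$ in its coset so that $g^{-1}Sg\subset T$. Then $\eta'=g^{-1}\eta$ lies in $\ft_\R$. The element $e'=g^{-1}e\in V^-$ belongs to a triple with neutral element $h'=2(x-\eta')$. We claim that $(\nu,h')\le0$.

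On each simple ideal of $\fg$ our form is a positive multiple of the Killing form. So it suffices to prove $\tr(\ad\nu\,\ad h')\le0$ on each simple ideal. Let $\fg_j$ be the $j$-eigenspace of $\ad h'$ in that ideal. For $j>0$, the map $(\ad e')^j:\fg_{-j}\to\fg_j$ is bijective. Since $e'\in V^-$, it preserves the increasing filtration by eigenvalues of $\ad\nu$. Hence $\tr(\ad\nu|\fg_j)\le\tr(\ad\nu|\fg_{-j})$. Multiplying by $j$ and summing over $j>0$ proves the claim.

It follows that
\[|\nu|^2=(\nu,x)=\tfrac12(\nu,h')+(\nu,\eta')\le(\nu,\eta')\le|\nu||\eta|\le|\nu|^2.\]
Therefore $|\eta|=|\nu|$ and $\eta=g\nu$.

\underline{Localization.} By the localization formula \cite{AB}, the restriction of $p$ to the Lie algebra of $S$ is a sum over the components of $(H/Q)^S$. A component containing no zero of the section contributes $0$, because on it $\mathcal E$ has a nowhere vanishing invariant section. So $p$ vanishes on $\fs$ unless $\eta$ is $H$-conjugate to $\nu$. If $\eta$ is $H$-conjugate to $\nu$, the two are conjugate under the Weyl group of $H$, and $p(\eta)=p(\nu)$. This proves (a) and (b).

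Finally take $(\fs,\eta)=(\R\nu,\nu)$. An $S$-fixed zero $gQ$ now has $g\nu=\nu$, so it is the base point. The base point is an isolated fixed point, since $\nu$ has positive eigenvalues on its tangent space. Only this point contributes, and we get
\[p(\nu)=\prod_{\beta(\nu)>0,\ \beta(x)=1}\beta(\nu)\Big/\prod_{\beta(\nu)>0,\ \beta(x)=0}\beta(\nu)>0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main}]
\underline{\bf Step 1} (Reduction step). Write $\pi$ as the Langlands quotient of $I_{P_1}^M(\sigma_\nu)$, as in \eqref{eq:L}. Let $N$ and $N'$ be the unipotent radicals of $P$ and $P'$. By (J1) and \eqref{eq:L}, $J^*_{P'|P}(\pi_\lambda)$ is the operator that $J^*_{P_1N'|P_1N}(\sigma_{\nu+\lambda})$ induces on a quotient. So we may assume that $\pi=\sigma$ is tempered.

By (J1) again, $J^*_{P'|P}$ is a product of operators induced from normalized operators for the groups $M_\alpha$. So we may assume that $P$ is maximal, $P'=\bar P$ and $\lambda=s\ta$. After twisting $\sigma$ and $\rho$ by a unitary character, it suffices to prove regularity at real $s$. We write $J(s)=J_{\bar P|P}(\sigma_{s\ta})$.

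\underline{\bf Step 2} (The local factors, and the case $s\ge0$). Let $\rho_{\lambda_\sigma}$ be the support of $\sigma$. By Lemma \ref{lem:triple}, $h=h_0+2\lambda_\sigma$ belongs to a triple commuting with $\fa_M^*$. For $b\in\hS_M$, this triple acts on the $b$-weight space of $\fa_M^*$ in $\fg$. Let the irreducible summands of that space have dimensions $2j+1$, listed with multiplicity. By \eqref{eq:gamma} and (M2),
\begin{equation}\label{eq:tele}
\gamma(s,\sigma,r_b)\sim\prod_{\beta|_{\fa_M^*}=b}\frac{s+\beta(h)/2}{s+\beta(h)/2-1}=\prod_j\frac{s+j}{s-j-1}.
\end{equation}
All $j$ are non-negative, so nothing cancels in the last product. Thus $L(s,\sigma,r_b)^{-1}$ and $\gamma(s,\sigma,r_b)$ have the same order at every $s\le0$. Put
\[\gamma_P(s)=\prod_{b\in\hS(P)}\gamma(b(s\ta),\sigma,r_b),\qquad\gamma_{\bar P}(s)=\prod_{b\in\hS(\bar P)}\gamma(b(s\ta),\sigma,r_b).\]
The operator $J(s)$ is regular for $s>0$ by (J2), and the inverse $L$-factors are entire. So it remains to prove that $\gamma_P(s)J(s)$ is regular for $s\le0$.

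The representation $\sigma$ is a constituent of a representation induced from $\rho_{\lambda_\sigma}$. By (J1) and (J3), $\mu(\sigma_{s\ta})$ is the product of the $\mu^{M_\alpha}(\rho_{\lambda_\sigma+s\ta})$ over the reduced roots $\alpha$ of $M_0$ in $N$. So \eqref{eq:mu} gives
\begin{equation}\label{eq:musigma}
\mu(\sigma_{s\ta})\sim\gamma_P(s)\gamma_{\bar P}(s).
\end{equation}
The weight spaces for $b$ and $-b$ are dual, so $\gamma_{\bar P}(s)\sim\gamma_P(-s)$ by \eqref{eq:tele}. Hence $\gamma_P^2$ and $\mu$ have the same order at $0$. By (J3), $|\mu|^{1/2}J(s)$ is an isometry for imaginary $s$ away from its singularities. So $\gamma_P(s)J(s)$ is bounded near $0$ on the imaginary axis, and it is regular at $0$.

\underline{\bf Step 3} (The case $s<0$). We prove that
\begin{equation}\label{eq:goal}
\gamma_P(s)^{-1}J(s)^{-1}\ \text{ is regular at every }s_0>0.
\end{equation}
By (J3) and \eqref{eq:musigma}, this says that $\gamma_{\bar P}(s)J_{P|\bar P}(\sigma_{s\ta})$ is regular for $s>0$. Exchanging $P$ and $\bar P$, which changes the sign of $\ta$, then finishes the proof.

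Put $\nu=s_0\ta$, $\lambda_0=\lambda_\sigma+\nu$ and $x=\lambda_0+h_0/2$. The pair $(\R\nu,\nu)$ is admissible by Lemma \ref{lem:triple}. Let $p$ and $d$ be as in Lemma \ref{lem:poly}. By \eqref{eq:tele}, $d$ is the order of the pole of $\gamma_P$ at $s_0$.

Let $\Omega$ be the component of the variety of cuspidal supports that contains $\theta=(M_0,\rho_{\lambda_0})$. Let $Y\subset\Omega$ consist of the supports of the representations $\delta_\lambda$, where $\delta$ is a discrete series of a Levi subgroup $M'$ with $\|\delta\|>\|\sigma\|$, and $\lambda\in\fa^*_{M',\C}$. A regular function on $\Omega$ that vanishes on $Y$, extended by zero to the other components, satisfies the hypothesis of Theorem \ref{thm:center}. So \eqref{eq:goal} follows once we find such a function $z$ with
\begin{equation}\label{eq:ord}
\operatorname{ord}_{s=s_0}z(\sigma_{s\ta})\le d.
\end{equation}

Let $\Gamma$ be the stabilizer of $\rho_{\lambda_0}$ in $N_G(M_0)/M_0$. It fixes $\rho$ and $\lambda_0$. The map $\xi\mapsto(M_0,\rho_{\lambda_0+\xi})$ identifies the analytic germ $(\fa_\C^*/\Gamma,0)$ with $(\Omega,\theta)$.

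Up to twist, only finitely many discrete series $\delta$ have support in $\Omega$ \cite[VIII.1]{Wal}. So the preimage of $Y$ in the variety of unramified twists of $\rho$ is a finite union of orbits of the groups $\{\chi_\lambda:\lambda\in\fa^*_{M',\C}\}$ with $M'\supset M_0$. In particular $Y$ is Zariski closed.

Suppose that one of these orbits passes through $\rho_{\lambda_0}$. After a unitary twist, the corresponding $\delta$ has support $\rho_{\lambda_0-\eta}$ with $\eta\in\fa^*_{M'}$. By \eqref{eq:pyth},
\[\|\delta\|^2+|\eta|^2=|\lambda_0|^2=\|\sigma\|^2+|\nu|^2,\]
so $|\eta|<|\nu|$. The pair $(\fa_{M'}^*,\eta)$ is admissible by Lemma \ref{lem:triple}. So $p$ vanishes on $\fa^*_{M',\C}$ by Lemma \ref{lem:poly}(a). Near $0$, the preimage of $Y$ in $\fa_\C^*$ is the union of these subspaces, and it is $\Gamma$-stable. Therefore the $\Gamma$-invariant polynomial
\[\tilde p(\xi)=\sum_{w\in\Gamma}p(w\xi)\qquad(\xi\in\fa_\C^*)\]
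defines a holomorphic germ on $\Omega$ at $\theta$ that vanishes on $Y$.

For $w\in\Gamma$, the tempered representation $w\sigma$ of $wMw^{-1}$ has support $\rho_{\lambda_0-w\nu}$. So $(\R w\nu,w\nu)$ is admissible by Lemma \ref{lem:triple}, and $p(w\nu)\ge0$ by Lemma \ref{lem:poly}(b). Hence $\tilde p(\nu)\ge p(\nu)>0$. By homogeneity, $\tilde p((s-s_0)\ta)$ vanishes to order exactly $d$ at $s_0$.

The ideal of holomorphic germs vanishing on $Y$ is generated by the regular functions vanishing on $Y$ \cite[n$^{\rm o}$~6]{Ser}. Write $\tilde p=\sum_ku_kz_k$, with $u_k$ holomorphic germs and $z_k$ regular functions vanishing on $Y$. Then at least one $z_k$ satisfies \eqref{eq:ord}.
\end{proof}

\begin{rem}
For generic $\sigma$ and maximal $P$ in characteristic zero, Theorem \ref{thm:center} is sharp. Indeed, Corollary \ref{cor:CS} for $\bar P$, together with \eqref{eq:musigma}, shows that $J(s)^{-1}$ has a pole of order exactly $d$ at $s_0$.
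\end{rem}

\section{lie models for supports of type (I) and (II)}\label{sec:models}
It remains to prove Proposition \ref{prop:model}.

\subsection{Type (II)}
Let $\fg$ be the subalgebra of $\hat\fg$ fixed by $\phi(W_F)$, with the restriction of the form chosen in Section \ref{sec:main}. It is reductive, because $\phi(W_F)$ acts on $\hat\fg$ through a relatively compact group. It contains $\fa^*$ and the triple $(e_0,h_0,f_0)$ defined by $\phi|_{SL_2}$.

Choose a maximal torus of the connected centralizer of $\phi(W_F)$ whose Lie algebra $\ft$ contains $\fa^*$ and $h_0$. Let $\ft_\R$ be the real span of its cocharacters. The centralizer of $\fa^*$ in $\hat\fg$ is the Lie algebra of $\hat M_0$. So (M1) is the statement that $\phi$ is discrete.

For (M2), write $r_c\circ\phi=\bigoplus_jU_j\otimes S_{2j+1}$, where $S_{2j+1}$ is the irreducible representation of $SL_2(\C)$ of dimension $2j+1$. Put $n_j=\dim U_j^{W_F}$. Frobenius acts semisimply on the inertia invariants of $U_j$, with eigenvalues of absolute value $1$. So the $L$-factors of $r_c\circ\phi$ and of its dual are both $\sim\prod_j(s+j)^{-n_j}$. Hence
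\[\gamma(s,r_c\circ\phi)\sim\prod_j\Bigl(\frac{s+j}{s-j-1}\Bigr)^{n_j}.\]
The $c$-weight space of $\fg$ is $\bigoplus_jS_{2j+1}^{\oplus n_j}$. The product in (M2) therefore telescopes to the same expression.

\subsection{Type (I)}
We use the following published results.
\begin{enumerate}[(S1)]
\item For each $c\in\hS_{M_0}$, either $\gamma(s,\rho,r_c)\sim1$ or $\gamma(s,\rho,r_c)\sim s/(s-1)$. Let $R$ be the set of $c$ of the second kind. Then $R=-R$, and $R$ meets each half-line in at most one point. See \cite[Theorem 3.5, Proposition 7.3, Corollary 7.6]{Sh90} and the proof of \cite[Proposition 3.1]{HO}.
\item If $\mu^{M_\alpha}(\rho)=0$, then the orthogonal reflection of $\fa^*$ attached to $\alpha$ is induced by an element of $N_{M_\alpha}(M_0)$ that fixes $\rho$. This is due to Harish-Chandra \cite[\S5.4.2]{Sil}.
\item Let $c\in R\cap\R\alpha^\vee$, and let $\lambda\in\fa^*$ be orthogonal to $\fa^*_{M_\alpha}$ with $c(\lambda)=1$. Then the representation of $M_\alpha$ induced from $\rho_\lambda$ has a generic discrete series constituent \cite[Theorem 8.1]{Sh90}.
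\item If $\sigma$ is generic and tempered, then no $\gamma(s,\sigma,r_b)$ has a zero with $s>0$ \cite[Theorem 1.1]{HO}.
\end{enumerate}

We claim that $R$ is a reduced crystallographic root system in its span. This is the equal parameter property, which is known from \cite{HO} and \cite{Sol}. Since we need it in this exact form, we derive it from (S1)--(S4).

By \eqref{eq:mu} and (S1), the factor $\mu^{M_\alpha}(\rho_\lambda)$ has the same real zeros and poles as $c(\lambda)^2/(c(\lambda)^2-1)$ if $c\in R\cap\R\alpha^\vee$. It has none if this intersection is empty. So $R$ can be read off from the poles of the functions $\mu^{M_\alpha}$, and it is stable under the stabilizer of $\rho$ in $N_G(M_0)$. By (S2), this stabilizer induces the reflection $s_c$ for every $c\in R$. Thus $R$ is a reduced system of roots for a finite reflection group, and that group preserves the lattice $X(M_0)_F$.

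Let $\beta,\beta'$ be distinct non-orthogonal simple roots of $R$, and write
\[s_\beta\beta'=\beta'+a\beta,\qquad s_{\beta'}\beta=\beta+a'\beta'\qquad(a,a'>0).\]
We must show that $a$ and $a'$ are integers. Because a lattice is preserved, $s_\beta s_{\beta'}$ has order $3$, $4$ or $6$. So $aa'\in\{1,2,3\}$.

Apply (S3) with $c=\beta$. This gives $\lambda$ with $\beta(\lambda)=1$ and $\beta'(\lambda)=-a/2$, and a generic discrete series $\sigma$ of $M=M_\alpha$ with support $\rho_\lambda$. Let $b$ be the restriction of $\beta'$ to $\fa_M^*$, which is non-zero. By \eqref{eq:gamma} and (S1),
\[\gamma(s,\sigma,r_b)\sim\prod_{c\in R\cap(\beta'+\R\beta)}\frac{s+c(\lambda)}{s+c(\lambda)-1}.\]
The numerator for $c=\beta'$ vanishes at $s=a/2>0$. By (S4), some denominator vanishes there too. The corresponding $c\in\beta'+\R\beta$ satisfies $c(\lambda)=\beta'(\lambda)+1$, so $c=\beta+\beta'$. Hence $\beta+\beta'\in R$.

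In the dihedral systems with $aa'\in\{1,2,3\}$, every positive root other than $\beta$ and $\beta'$ is one of
\[\beta'+a\beta,\qquad\beta+a'\beta',\qquad2\beta'+a\beta,\qquad2\beta+a'\beta'.\]
Therefore $a=1$ or $a'=1$, and both are integers. This proves the claim.

Now let $\fg$ be the reductive Lie algebra with Cartan subalgebra $\ft=\fa_\C^*$ and root system $R$. Put $\ft_\R=\fa^*$ and $h_0=0$. The inner product on $\fa^*$ is invariant under the Weyl group of $R$, so it extends to an invariant form on $\fg$. Condition (M1) holds because $\ft$ is its own centralizer, and (M2) is (S1). This completes the proof of Proposition \ref{prop:model}, and with it the proof of Main Theorem \ref{main}.\qed

\begin{thebibliography}{Luo21b}
\bibitem[AB84]{AB} M. Atiyah and R. Bott, \emph{The moment map and equivariant cohomology}, Topology \textbf{23} (1984), 1--28.
\bibitem[Art13]{Art} J. Arthur, \emph{The endoscopic classification of representations: orthogonal and symplectic groups}, Amer. Math. Soc. Colloq. Publ. 61, 2013.
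\bibitem[BD84]{BD} J. Bernstein (written by P. Deligne), \emph{Le ``centre'' de Bernstein}, Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984, 1--32.
\bibitem[Che26]{Chen} Q. Chen, \emph{Spectral intertwining operators}, arXiv:2606.17560.
\bibitem[Ciu26]{Ciu} D. Ciubotaru, \emph{Jantzen filtrations for graded affine Hecke algebras}, arXiv:2609.03651.
\bibitem[CS98]{CS} W. Casselman and F. Shahidi, \emph{On irreducibility of standard modules for generic representations}, Ann. Sci. \'Ecole Norm. Sup. \textbf{31} (1998), 561--589.
\bibitem[Dro25]{Dro1} J. Droschl, \emph{Poles of intertwining operators in terms of irreducible components of Lusztig's characteristic variety in type A}, arXiv:2508.13817.
\bibitem[Dro26]{Dro2} J. Droschl, \emph{Generalized Jantzen filtration, hyperbolic restriction, and characteristic cycles}, arXiv:2608.29312.
\bibitem[Fra98]{Fr} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{31} (1998), 181--279.
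\bibitem[Hei04]{Hei04} V. Heiermann, \emph{D\'ecomposition spectrale et repr\'esentations sp\'eciales d'un groupe r\'eductif $p$-adique}, J. Inst. Math. Jussieu \textbf{3} (2004), 327--395.
\bibitem[Hei06]{Hei06} V. Heiermann, \emph{Orbites unipotentes et p\^oles d'ordre maximal de la fonction $\mu$ de Harish-Chandra}, Canad. J. Math. \textbf{58} (2006); arXiv:math/0404177.
\bibitem[HO13]{HO} V. Heiermann and E. Opdam, \emph{On the tempered $L$-functions conjecture}, Amer. J. Math. \textbf{135} (2013), 777--799; numbering as in arXiv:0908.0699.
\bibitem[Kir84]{Kir} F. Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton Univ. Press, 1984.
\bibitem[Luo21a]{Luo} C. Luo, \emph{Casselman--Shahidi's conjecture on normalized intertwining operators for groups of classical type}, arXiv:2112.03531.
\bibitem[Luo21b]{Luo2} C. Luo, \emph{Holomorphy of normalized intertwining operators for certain induced representations I: a toy example}, arXiv:2112.03913.
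\bibitem[Lus02]{Lus} G. Lusztig, \emph{Cuspidal local systems and graded Hecke algebras, III}, Represent. Theory \textbf{6} (2002), 202--242.
\bibitem[M{\oe}g14]{Moe} C. M{\oe}glin, \emph{Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de Langlands}, Contemp. Math. \textbf{614} (2014), 295--336.
\bibitem[Mok15]{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. \textbf{235} (2015), no.~1108.
\bibitem[MW89]{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{22} (1989), 605--674.
\bibitem[Ren10]{Ren} D. Renard, \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques}, Cours Sp\'ecialis\'es 17, Soc. Math. France, 2010.
\bibitem[Ser56]{Ser} J.-P. Serre, \emph{G\'eom\'etrie alg\'ebrique et g\'eom\'etrie analytique}, Ann. Inst. Fourier \textbf{6} (1956), 1--42.
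\bibitem[Sha81]{Sh81} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. \textbf{103} (1981), 297--355.
\bibitem[Sha90]{Sh90} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. \textbf{132} (1990), 273--330.
\bibitem[Sil79]{Sil} A. Silberger, \emph{Introduction to harmonic analysis on reductive $p$-adic groups}, Princeton Univ. Press, 1979.
\bibitem[Sol23]{Sol} M. Solleveld, \emph{On submodules of standard modules}, arXiv:2309.10401.
\bibitem[Vin76]{Vin} E. B. Vinberg, \emph{The Weyl group of a graded Lie algebra}, Math. USSR Izv. \textbf{10} (1976), 463--495.
\bibitem[Wal03]{Wal} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003), 235--333.
\bibitem[Xu17]{Xu} B. Xu, \emph{On the cuspidal support of discrete series for $p$-adic quasisplit $Sp(N)$ and $SO(N)$}, Manuscripta Math. \textbf{154} (2017), 441--502.
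\end{thebibliography}

\end{document}
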